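\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\bl}{\mathord{\circ}}
\newcommand{\rt}[1]{\mathord{\triangleright_{#1}}}
\newcommand{\lt}[1]{\mathord{\triangleleft_{#1}}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sB}{\mathsf{b}}
\newcommand{\sd}{\mathsf{d}}

\begin{document}

\title[Free loop homology and homotopy equivalences]{Free loop homology does not detect homotopy equivalences of finite complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{55P35, 19D10, 55P10, 16S34}
\keywords{Free loop space, Whitehead theorem, coHochschild complex, algebraic $K$-theory of spaces, group rings, Turing machines}

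\begin{abstract}
We construct inclusions $Y\subset X$ of finite complexes, as highly connected as we please, which induce isomorphisms on the integral homology of free loop spaces although $X$ and $Y$ are not homotopy equivalent. The isomorphism persists in all finite covers, and for spaces of maps from any finite complex of small enough dimension. It follows that the coHochschild complex, topological cyclic homology, Waldhausen's $A$-theory and the stable $h$-cobordism space all fail to detect homotopy equivalences of finite complexes. The main ingredient is a matrix over an integral group ring which is nilpotent modulo every prime but is not nilpotent.
\end{abstract}

\maketitle

\section{Introduction}

Write $\Lambda Y=\Map(S^1,Y)$ for the \textit{free loop space} of a connected space $Y$, and $\Omega Y$ for its based loop space. When $Y$ is the realization of a simplicial set, Rivera and Saneblidze \cite{RS} compute $H_*(\Lambda Y)$ by a small chain complex, the \textit{hat-coHochschild complex}, with no restriction on the fundamental group. They note that a weak equivalence induces a quasi-isomorphism of these complexes. This article is about the converse: \textit{is a map of finite complexes which induces an isomorphism on $H_*(\Lambda(-);\Z)$ a homotopy equivalence?}

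There are reasons to expect so. A space is a retract of its free loop space, so for simply connected spaces the answer is yes by Whitehead's theorem. The usual counterexamples to a homological Whitehead theorem, such as plus constructions, kill elements of the fundamental group, and $H_0(\Lambda Y)$ notices this at once. Moreover, the homology of the \textit{based} loop space does detect all weak equivalences; this is behind the theorem of Rivera, Wierstra and Zeinalian \cite{RWZ}. The closest negative result that we know is due to Arlin and Christensen \cite{AC}, who show that unbased homotopy classes of maps from spheres do not detect equivalences of infinite complexes.

We prove that the answer is no. We construct a finite complex $Y$ and, for every $k\geq 3$, a complex $X_k$ obtained from $Y$ by attaching $24$ cells of dimensions $k$, $k+1$ and $k+2$. No two of the spaces $Y,X_3,X_4,\dots$ are homotopy equivalent, and yet the inclusions induce isomorphisms
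\[
H_*(\Lambda Y;\Z)\xrightarrow{\ \cong\ } H_*(\Lambda X_k;\Z).
\]
The same holds in every finite cover, and with the circle replaced by any finite complex of dimension at most $k-2$. As a consequence $A(Y)\to A(X_k)$ is an equivalence, where $A$ is Waldhausen's algebraic $K$-theory of spaces. We know of no earlier example of either phenomenon for finite complexes.

The topological mechanism is the familiar fact that homology with local coefficients vanishes if some central loop $t$ acts on the coefficients with $t-1$ invertible. Suppose that such a loop acts on the new cells by the scalar $2$. The additional homology of the fibers of the free loop fibration is made of tensor powers, on which $t$ acts by $2^m$ with $m\geq1$. All of it disappears, provided that the integers $2^m-1$ are invertible. This is easy to arrange with rational coefficients, or with infinitely many cells. To do it over $\Z$ with finitely many cells, we need a finite complex of free modules over a group ring whose homology is a nonzero \textit{rational vector space}. Hall \cite{Hall} found rational vector spaces which are finitely generated over integral group rings, but we need a finite free resolution as well.

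In section 2 we construct a $6\times 6$ matrix over an integral group ring which is nilpotent modulo every prime and is not nilpotent; it will provide such a resolution. The matrix is the transition operator of a Turing machine which multiplies by $m-1$ whenever it crosses $m$ blank cells, and which cannot run for long without doing so for every small $m$. The encoding of Turing machines in group rings of wreath products comes from the work of Austin \cite{Austin} and Grabowski \cite{Grabowski} on the Atiyah problem. The recursive searches which control a machine on \textit{all} configurations are an idea of Hooper \cite{Hooper}, developed in \cite{KO} and \cite{COT}. We give complete proofs for the machine that we use. The complexes $X_k$ and the main theorem are in section 3. In section 4 we draw the consequences for the coHochschild complex, for $A$-theory and for spaces of $h$-cobordisms.

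The closed geodesic problem has recently been solved for finite fundamental groups \cite{CDZ}, \cite{Wang}, following the solution for spheres \cite{OAI}. For infinite fundamental groups one looks to the higher homotopy groups as a source of homology in the free loop space, as in \cite{BH} and \cite{SZ}. Our examples show that new higher homotopy groups need not produce any homology at all. They are not closed manifolds, however, and we do not settle the question above for maps between closed manifolds.

\section{A matrix which is nilpotent modulo every prime}

\subsection{The machine}

We use an alphabet of $17$ symbols. Eleven of them have names: the \textit{blank} $\bl$, the symbol $\sa$, and the symbols $\sB_i,\sB'_i,\sd_i$ for $i=0,1,2$. The other six are there for convenience in 2.4.

A \textit{tape} is an arbitrary function from $\Z$ to the alphabet. A \textit{configuration} is a tape together with a \textit{head}, which sits between two adjacent cells, faces right or left, and carries a \textit{message} $i\in\{0,1,2\}$. We denote the six states of the head by $\rt{i}$ and $\lt{i}$, and we display only the relevant part of the tape. Let $\mathcal M$ be the free abelian group on the set of configurations.

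Consider the following rules, where $i\in\{0,1,2\}$ and $x$ is any non-blank symbol.
\[
\begin{array}{ll}
(1) & \rt{i}\,\bl\,x\ \longmapsto\ \bl\,\rt{i}\,x \\[1mm]
(2) & \rt{i}\,\bl\,\bl\ \longmapsto\ \sa\,\rt{2}\,\sB_i \\[1mm]
(3) & \rt{2}\,\sB_i\,\bl\ \longmapsto\ \bl\,\lt{0}\,\sB_i+\bl\,\lt{0}\,\sB'_i,
      \qquad \rt{2}\,\sB'_i\,\bl\ \longmapsto\ \bl\,\lt{0}\,\sB'_i \\[1mm]
(4) & \rt{0}\,\sa\ \longmapsto\ \lt{2}\,\sa \\[1mm]
(5) & \rt{2}\,\sB_i\,x\ \longmapsto\ \rt{2}\,\sd_i\,x,
      \qquad \rt{2}\,\sB'_i\,x\ \longmapsto\ \rt{2}\,\sd_i\,x \\[1mm]
(6) & \bl\,\rt{2}\,\sd_i\ \longmapsto\ \bl\,\lt{1}\,\sd_i \\[1mm]
(7) & \bl\,\rt{1}\,\sa\ \longmapsto\ \lt{2}\,\sa\,\bl \\[1mm]
(8) & \sa\,\rt{2}\,\sd_i\ \longmapsto\ \bl\,\bl\,\rt{i}
\end{array}
\]
We add the mirror image of each rule and give it the same number. For instance, the mirror image of (7) is $\sa\,\lt{1}\,\bl\mapsto \bl\,\sa\,\rt{2}$. At most one rule applies to any configuration. Define the linear operator
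\[
N:\mathcal M\to\mathcal M
\]
by applying that rule, and by zero if no rule applies. Every statement below has a mirror image, which we use without comment.

\subsection{Searches}

A head facing a run of blanks crosses it as follows. It stores its message in a marker $\sB_i$ and drops an anchor $\sa$. It then pushes the marker to the end of the run one cell at a time, going back to the anchor after each push. Finally it pulls the anchor up in the same way, and erases both. Each of the trips between anchor and marker is itself a crossing of a shorter run.

We write $\xi\Rightarrow\eta$ to mean that $N^n\xi=\eta$, whatever the undisplayed part of the tape may be, for some $n$ which depends only on the lengths of the displayed runs of blanks. Extend the notation linearly in each cell, and put $\nu(\sB_i)=\sB_i+\sB'_i$ and $\nu(\sB'_i)=\sB'_i$.

\begin{proposition}\label{search}
There are positive integers $w_m$ and $v_m$, for $m\geq0$, such that
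\begin{itemize}
\item[(i)] $\rt{i}\,\bl^m\,x\ \Rightarrow\ w_m\cdot\bl^m\,\rt{i}\,x$ for every non-blank $x$;
\item[(ii)] $\sa\,\bl^{m-1}\,\rt{2}\,y\,\bl\ \Rightarrow\ w_m^2\cdot\sa\,\bl^m\,\rt{2}\,\nu(y)$ for $m\geq1$ and $y\in\{\sB_i,\sB'_i\}$;
\item[(iii)] $\sa\,\bl^m\,\rt{2}\,\sd_i\ \Rightarrow\ v_m\cdot\bl^{m+2}\,\rt{i}$.
\end{itemize}
Moreover $m-1$ divides $w_m$ for $m\geq 2$.
\end{proposition}

\begin{proof}
Suppose that (i) holds for all lengths up to $m$. Then (ii) holds for $m$, by rule (3), a leftward use of (i), rule (4), and a rightward use of (i).

For $m=0$, statement (iii) is rule (8), and $v_0=1$. For $m\geq1$, rule (6), statement (i), rule (7) and statement (i) again give
\begin{multline*}
\sa\,\bl^m\,\rt{2}\,\sd_i\ \Rightarrow\ w_m\cdot\sa\,\lt{1}\,\bl^m\,\sd_i\ \Rightarrow\ w_m\cdot\bl\,\sa\,\rt{2}\,\bl^{m-1}\,\sd_i\\
\Rightarrow\ w_mw_{m-1}\cdot\bl\,\sa\,\bl^{m-1}\,\rt{2}\,\sd_i.
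\end{multline*}
So (iii) follows by induction, with $v_m=w_mw_{m-1}v_{m-1}$.

It remains to prove (i). It is trivial for $m=0$ and is rule (1) for $m=1$, so $w_0=w_1=1$. Let $m\geq2$ and assume (i) for all smaller lengths. Apply rule (2), and then (ii) for the lengths $1,\dots,m-2$. Since $\nu^{m-2}(\sB_i)=\sB_i+(m-2)\sB'_i$, we get
\[
\rt{i}\,\bl^m\,x\ \Rightarrow\ (w_1\cdots w_{m-2})^2\cdot\sa\,\bl^{m-2}\,\rt{2}\,\big(\sB_i+(m-2)\sB'_i\big)\,x.
\]
Rule (5) replaces the bracket by $(m-1)\sd_i$. Now (iii) gives (i), with
\[
w_m=(m-1)(w_1\cdots w_{m-2})^2\,v_{m-2}. \qedhere
\]
\end{proof}

The head moves by at most one cell in each step, so the crossing in (i) takes at least $m$ steps. Since $w_m\neq0$, the operator $N$ is not nilpotent.

\subsection{Reduction modulo a prime}

Proposition \ref{search} describes well-formed computations. We now have to control all configurations, including those with meaningless tapes.

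\begin{proposition}\label{modp}
For every prime $p$ there is an $n$ such that $N^n\mathcal M\subset p\mathcal M$.
\end{proposition}

\begin{proof}
Call a set $S$ of configurations \textit{null} if there is an $n$ with $N^n\xi\in p\mathcal M$ for all $\xi\in S$. A finite union of null sets is null. A set is also null if each of its elements is taken, within a bounded number of steps, to a linear combination of elements of a fixed null set.

Let $U$ be the set of configurations with at least $p+3$ blanks immediately ahead of the head. To such a configuration we may apply rule (2), followed by Proposition \ref{search}(ii) for $m=1,\dots,p+1$. The result is divisible by $w_{p+1}$, hence by $p$. So $U$ is null. Outside $U$, Proposition \ref{search}(i) brings the head to the next non-blank symbol, with its message unchanged, in a bounded number of steps. In proving that a set is null we may therefore always \textit{complete the search} in this way.

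Let $W_m$ be the set of configurations with at least $m$ blanks immediately behind the head. Let $V_m\subset W_m$ consist of those in which the head carries the message $2$ and faces a non-blank symbol. We claim that
\begin{equation}\label{VW}
V_m\text{ null}\ \Longrightarrow\ W_{m+1}\text{ null},\qquad
V_0\text{ null}\ \Longrightarrow\ W_0\text{ null}.
\end{equation}
Indeed, start in $W_{m+1}$ and complete the search. If the message is $2$, we are in $V_m$. Otherwise $N$ gives zero unless rule (4) or rule (7) applies. Either rule turns the head around, gives it the message $2$, and leaves at least $m$ blanks ahead of it. Completing the search, we arrive in $V_m$. The second implication is proved in the same way.

The set $V_{p+3}$ is null. On its elements, either $N$ vanishes, or rule (3) applies, or rule (6) applies, or rule (5) applies and is followed by rule (6). In the last three cases the head turns around, and we arrive in $U$.

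Suppose that $V_{m+1}$ is null. Up to reflection, an element of $V_m\setminus V_{m+1}$ has the form $x\,\bl^m\,\rt{2}\,y$ with $x$ and $y$ non-blank. There are four cases.
\begin{itemize}
\item[(a)] The symbol $y$ is $\sB_i$ or $\sB'_i$ and is followed by a blank. If $x=\sa$, then Proposition \ref{search}(ii) takes us into $V_{m+1}$. If $x\neq\sa$, then after rule (3) and a search the head faces $x$ with the message $0$, and no rule applies.
\item[(b)] The symbol $y$ is $\sd_i$. If $x=\sa$, then Proposition \ref{search}(iii) takes us into $W_{m+2}$, which is null by (\ref{VW}). If $x\neq\sa$ and $m=0$, no rule applies. If $x\neq\sa$ and $m>0$, then after rule (6) and a search the head faces $x$ with the message $1$, and no rule applies.
\item[(c)] The symbol $y$ is $\sB_i$ or $\sB'_i$ and is followed by a non-blank symbol. Rule (5) leads to case (b).
\item[(d)] The symbol $y$ is none of these. No rule applies.
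\end{itemize}
Hence $V_m$ is null. By descending induction $V_0$ is null, and by (\ref{VW}) so is $W_0$, which is the set of all configurations.
\end{proof}

\subsection{The matrix $P$}

Let $D$ be the dihedral group of order $8$, with central involution $c$. The standard two-dimensional representation identifies $\frac{1-c}{2}\,\Z[\frac12][D]$ with $M_2(\Z[\frac12])$. So for $H=D^4$ there is a central idempotent $e\neq1$ in $\Z[\frac12][H]$ with $e\,\Z[\frac12][H]\cong M_{16}(\Z[\frac12])$. Let
\[
\Gamma=H\wr\Z=\Big(\bigoplus_{j\in\Z}H\Big)\rtimes\Z .
\]

\begin{theorem}\label{matrix}
There is a matrix $P\in M_6(\Z\Gamma)$ which is nilpotent modulo every prime and is not nilpotent.
\end{theorem}

\begin{proof}
Let $\mathcal R_0=M_{16}(\Z)\times\Z$. It acts block diagonally on the free abelian group on our $17$ symbols; we place the eleven named symbols in the first block. Let
\[
\mathcal R=\Big(\bigotimes_{j\in\Z}\mathcal R_0\Big)\rtimes\Z,
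\]
where the tensor product is the union of the finite ones and the generator $s$ of $\Z$ shifts the factors. The ring $\mathcal R$ acts on the free abelian group on the pairs consisting of a tape and a position of the head. The $j$-th tensor factor acts on the $j$-th cell counted from the head, and $s$ moves the head by one cell. Taking the six states into account, $M_6(\mathcal R)$ acts on $\mathcal M$.

Each rule is a sum of products of the following operators: matrix units between named symbols, the projection onto the non-blank symbols, powers of $s$, and matrix units between states. So $N$ is the action of a matrix in $M_6(\mathcal R)$, which we also denote by $N$.

If an element $\sum_j s^ja_j$ of $\mathcal R$ acts by an operator divisible by $p$, then it lies in $p\mathcal R$. Indeed, different values of $j$ move the head to different positions, so each $a_j$ acts by an operator divisible by $p$. And $a_j$ lies in some $\mathcal R_0^{\otimes l}$, which is an additive direct summand of $\operatorname{End}((\Z^{17})^{\otimes l})$. By Propositions \ref{search} and \ref{modp}, the matrix $N\in M_6(\mathcal R)$ is thus nilpotent modulo every prime and is not nilpotent.

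The map $(b,n)\mapsto b+n(1-e)$ is an injective ring homomorphism $\mathcal R_0\to\Z[\frac12][H]$. It induces an injective ring homomorphism $\mathcal R\to\Z[\frac12][\Gamma]$. Let $P$ be the image of $2^lN$, with $l$ so large that $P\in 2M_6(\Z\Gamma)$. Then $P$ is not nilpotent, it vanishes modulo $2$, and it is nilpotent modulo every odd prime.
\end{proof}

We need a finitely presented group containing $\Gamma$. Let $G$ be \textit{Houghton's group} of those permutations of $\mathbb N\times\{1,2,3\}$ which are translations on each of the three rays outside a finite set. It is finitely presented \cite[Theorem 5.1]{Brown}. The group $\Gamma$ acts faithfully on $H\times\Z$. Identify this set with $\Z$ in such a way that the shift becomes translation by $|H|$, and identify $\Z$ with the union of two of the rays. This embeds $\Gamma$ in $G$, and from now on we regard $P$ as a matrix over $\Z G$.

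\section{Finite complexes with the same free loop homology}

Homology is taken with integer coefficients unless others are indicated.

\subsection{Positive modules}

We call a $\Z[t^{\pm1}]$-module \textit{positive} if it is a rational vector space and each of its elements is killed by a finite product of factors $t-2^m$ with $m\geq1$. Kernels and cokernels of maps between positive modules are positive. So are extensions of positive modules, and tensor products of positive modules with the diagonal action of $t$. On a positive module $t-1$ is invertible. A positive module remains positive if $t$ is replaced by $t^j$ with $j\geq1$.

\begin{proposition}\label{positive}
Let $E$ be a simply connected space, and let $t$ be a homotopy self-equivalence of $E$. Then $\widetilde H_q(E)$ is positive for all $q$ if and only if $\pi_q(E)$ is positive for all $q$.
\end{proposition}

\begin{proof}
We may assume that $t$ preserves a base point. Under either hypothesis $E$ is a rational space, so we may use rational coefficients. Consider the cobar spectral sequence \cite{Adams}, which is natural in $E$. It shows that each $\widetilde H_q(\Omega E)$ has a finite filtration whose quotients are subquotients of sums of nonempty tensor products of groups $\widetilde H_j(E)$. The bar spectral sequence shows the same with $E$ and $\Omega E$ interchanged. Hence $\widetilde H_*(E)$ is positive if and only if $\widetilde H_*(\Omega E)$ is. By the theorem of Milnor and Moore \cite[Appendix]{MM}, $H_*(\Omega E;\Q)$ is naturally the enveloping algebra of $\pi_*(\Omega E)$. Thus $\pi_*(\Omega E)$ is a submodule of $\widetilde H_*(\Omega E)$, and $\widetilde H_*(\Omega E)$ is a quotient of the sum of the nonempty tensor powers of $\pi_*(\Omega E)$. So one of these is positive if and only if the other is.
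\end{proof}

\subsection{A criterion for mapping spaces}

Let the circle act on a space $B$, and let $\mathcal H$ be a local system on $B$. Monodromy along the orbits is an automorphism $t$ of $\mathcal H$. The action is a homotopy from the identity of $B$ to itself, so $t$ induces the identity of $H_*(B;\mathcal H)$. In particular,
\begin{equation}\label{center}
H_*(B;\mathcal H)=0\quad\text{if $t-1$ is invertible on $\mathcal H$.}
\end{equation}

\begin{proposition}\label{criterion}
Let $k\geq3$, and let $(X,Y)$ be a $(k-1)$-connected pair of connected CW complexes which admits a retraction $r:X\to Y$. Let the circle act on $Y$, and suppose that $\pi_q(X,Y)$ is positive for all $q\geq k$ with respect to monodromy along the orbits. Then for every finite complex $L$ of dimension at most $k-2$ the inclusion
\[
\Map(L,Y)\to\Map(L,X)
\]
induces an isomorphism on homology.
\end{proposition}

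\begin{proof}
Replace $r$ by a fibration $\widehat X\to Y$ with a section $\sigma$. Its fibers $F_y$ are $(k-1)$-connected, and the local system $y\mapsto\pi_q(F_y,\sigma(y))$ is $\pi_q(X,Y)$. Composition gives a fibration
\begin{equation}\label{fibration}
\Map(L,\widehat X)\to\Map(L,Y)
\end{equation}
with a section. Its fiber $S_\gamma(L)$ over $\gamma$ is the space of lifts of $\gamma$, based at $\sigma\gamma$. The circle acts on $\Map(L,Y)$ through its action on $Y$.

We claim that $S_\gamma(L)$ is simply connected, and that its homotopy groups are positive with respect to monodromy along the orbit of $\gamma$. We use induction on the number of cells of $L$, starting from the empty complex. Let $L=L'\cup e^i$, and let $x$ be the center of $e^i$. Restriction to $L'$ gives a fibration sequence
\[
\Omega^iF_{\gamma(x)}\to S_\gamma(L)\to S_{\gamma|L'}(L'),
\]
whose homotopy exact sequence is a sequence of local systems as $\gamma$ varies. Since $i\leq k-2$, the fiber is simply connected. As $\gamma$ runs around its orbit, $\gamma(x)$ runs around its orbit in $Y$. So $\pi_q(\Omega^iF_{\gamma(x)})=\pi_{q+i}(X,Y)$ is positive, and the claim follows from the exact sequence.

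By Proposition \ref{positive}, the groups $H_b(S_\gamma(L))$ are positive for $b>0$. By (\ref{center}), the $E^2$-term of the Serre spectral sequence of (\ref{fibration}) vanishes outside the row $b=0$, over every component of the base. Hence (\ref{fibration}) is a homology isomorphism, and so is its section.
\end{proof}

\subsection{An explicit construction of $X_k$}

Let $Y_0$ be a finite connected $2$-complex with fundamental group $G$. Put
\[
Y_1=S^1\times Y_0,\qquad Y=S^1\times Y_1,\qquad
\pi=\pi_1(Y)=\langle t\rangle\times\langle z\rangle\times G,
\]
where $z$ is the class of the circle factor of $Y_1$ and $t$ is the class of the other circle. The circle acts on $Y$ by rotating the first factor. We orient it so that monodromy along the orbits is the action of $t$.

Let $\alpha=1-zP$, and let it act by right multiplication on row vectors. Fix $k\geq3$, and let $C$ be the Koszul complex of the commuting operators $\alpha$ and $t-2$:
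\[
C_{k+2}=(\Z\pi)^6\ \xrightarrow{\ d\ }\ C_{k+1}=(\Z\pi)^{12}\ \xrightarrow{\ d\ }\ C_k=(\Z\pi)^6,
\]
\[
d(u)=\big(u\alpha,\ u(t-2)\big),\qquad d(u,v)=u(t-2)-v\alpha .
\]

\begin{proposition}\label{koszul}
The homology of $C$ is concentrated in degree $k$. The module $K=H_k(C)$ is a nonzero rational vector space on which $t$ acts by $2$.
\end{proposition}

\begin{proof}
Let $R=\Z G[z^{\pm1}]$, and let $K_0$ be the cokernel of $\alpha:R^6\to R^6$. Looking at the lowest power of $z$, we see that $\alpha$ is injective. Modulo any prime $p$ it is invertible, because $zP$ is nilpotent modulo $p$. By the snake lemma, multiplication by $p$ is bijective on $K_0$. So $K_0$ is a rational vector space.

If $K_0$ were zero, $\alpha$ would have an inverse in $M_6(R)$. Its inverse over the Laurent series ring $\Z G((z))$ is $\sum_{j\geq0}z^jP^j$, which has infinitely many nonzero terms because $P$ is not nilpotent. Hence $K_0\neq0$.

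Finally, $C$ is a shift of the tensor product over $\Z$ of the resolution $\alpha:R^6\to R^6$ of $K_0$ with the resolution $t-2:\Z[t^{\pm1}]\to\Z[t^{\pm1}]$ of $\Z[\frac12]$. So its only homology is $\Z[\frac12]\otimes K_0\cong K_0$.
\end{proof}

We now realize $C$ by attaching cells to $Y$, keeping a retraction $r$ onto $Y$ at each stage. Tildes denote universal covers.

Let $Z'$ be the wedge of $Y$ with six $k$-spheres, and let $r$ collapse the spheres. By the Hurewicz theorem, the kernel of $r_*:\pi_k(Z')\to\pi_k(Y)$ is $C_k$. Attach twelve $(k+1)$-cells along the images under $d$ of the basis of $C_{k+1}$. We obtain a complex $Z''$, over which $r$ extends.

We have $\pi_{k+1}(Z'',Z')=C_{k+1}$, and the boundary map to $\pi_k(Z')$ is $d$. So for each basis element $u$ of $C_{k+2}$, the element $d(u)$ lifts to $\pi_{k+1}(Z'')$. After subtracting an element of $\pi_{k+1}(Y)$, we may assume that the lift is killed by $r_*$. Attach six $(k+2)$-cells along these lifts, and call the result $X_k$.

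Taking all attaching maps cellular, we have a finite complex $X_k$ which retracts onto $Y$. The pair $(X_k,Y)$ is $(k-1)$-connected, and the cellular chain complex of $(\widetilde X_k,\widetilde Y)$ is $C$.

\begin{proposition}\label{homotopy}
The module $\pi_q(X_k,Y)$ is positive for all $q\geq k$.
\end{proposition}

\begin{proof}
We have $\widetilde Y=\R\times\widetilde Y_1$, and the deck transformation $t$ translates the first factor. So the composite
\[
\rho:\widetilde X_k\xrightarrow{\ \widetilde r\ }\widetilde Y\to\widetilde Y_1
\]
is invariant under $t$. Let $F\to\widetilde X_k$ be the pullback along $\rho$ of the path fibration of $\widetilde Y_1$, and let $F_0\subset F$ be the part over $\widetilde Y$. Then $t$ acts on the pair $(F,F_0)$, by the deck transformation on the base and by the identity on paths. The space $F_0$ is the product of $\R$ with a based path space, so it is contractible. Hence
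\[
\pi_q(F)\cong\pi_q(F,F_0)\cong\pi_q(\widetilde X_k,\widetilde Y)\cong\pi_q(X_k,Y),
\]
compatibly with $t$. In particular $F$ is simply connected.

The relative Serre spectral sequence of $(F,F_0)\to(\widetilde X_k,\widetilde Y)$ has
\[
E^2_{a,b}=H_a\big(\widetilde X_k,\widetilde Y;H_b(\Omega\widetilde Y_1)\big).
\]
By Proposition \ref{koszul} and the flatness of $K$ over $\Z$, this is $K\otimes H_b(\Omega\widetilde Y_1)$ for $a=k$ and is zero otherwise. Therefore
\[
\widetilde H_{k+b}(F)\cong K\otimes H_b(\Omega\widetilde Y_1),
\]
with $t$ acting on the first factor only. So $\widetilde H_*(F)$ is a rational vector space on which $t$ acts by $2$. Now apply Proposition \ref{positive}.
\end{proof}

We can now prove our main theorem.

\begin{theorem}\label{main}
The finite complexes $Y\subset X_k$, for $k\geq3$, have the following properties.
\begin{itemize}
\item[(i)] The pair $(X_k,Y)$ is $(k-1)$-connected, and $Y$ is a retract of $X_k$.
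\item[(ii)] No two of the spaces $Y,X_3,X_4,\dots$ are homotopy equivalent.
\item[(iii)] The inclusion induces an isomorphism $H_*(\Lambda Y;\Z)\to H_*(\Lambda X_k;\Z)$.
\item[(iv)] More generally, let $(X',Y')$ be a connected finite cover of $(X_k,Y)$, and let $L$ be a finite complex of dimension at most $k-2$. Then
\[
H_*(\Map(L,Y');\Z)\to H_*(\Map(L,X');\Z)
\]
is an isomorphism.
\end{itemize}
\end{theorem}

\begin{proof}
Part (i) holds by construction. The space $\widetilde Y$ is homotopy equivalent to the $2$-complex $\widetilde Y_0$, so it has no homology in degrees $q\geq3$. In those degrees $H_q(\widetilde X_k)\cong H_q(C)$, which is nonzero exactly for $q=k$. This proves (ii).

Part (iii) is a special case of (iv). To prove (iv), note that the retraction lifts to $X'\to Y'$. The rotation flow on $Y$ lifts to $Y'$, where it is periodic with some period $j\geq1$. So the circle acts on $Y'$, and monodromy along its orbits is $t^j$. By Proposition \ref{homotopy}, the groups $\pi_q(X',Y')=\pi_q(X_k,Y)$ are positive with respect to $t^j$. Proposition \ref{criterion} now applies.
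\end{proof}

\begin{remark}\normalfont
Some bound on $\dim L$ is needed, since $\pi_0\Map(S^k,Y)\to\pi_0\Map(S^k,X_k)$ is not onto. The proof of (i), (iii) and (iv) uses nothing about $Y_0$ except that its fundamental group contains $\Gamma$, so it works for any such connected CW complex. For our choice, $\pi$ is elementary amenable and $X_3$ has dimension five.
\end{remark}

\begin{remark}\normalfont
No example satisfying (iv) has a virtually polycyclic fundamental group. Let $(X,Y)$ be a pair of finite complexes with the same such fundamental group, and suppose that the inclusion is not a homotopy equivalence. The first nonzero module $H_q(\widetilde X,\widetilde Y)$ is finitely generated, so it has a simple quotient. This quotient is finite by a theorem of Roseblade \cite{Roseblade}. A subgroup of finite index acts trivially on it, and so $H_q(X',Y')\neq0$ for the corresponding cover.
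\end{remark}

\begin{remark}\normalfont
Our method does not give a map between closed manifolds. For a map of degree one, Poincar\'e duality pairs the eigenvalue $2$ of a central element with the eigenvalue $\frac12$, and positivity is lost. We do not know whether a map of closed manifolds which induces an isomorphism on integral free loop homology must be a homotopy equivalence.
\end{remark}

\section{Algebraic consequences}

\subsection{The hat-coHochschild complex}

For a connected simplicial set $S$, let $\widehat\Omega C_*(S)$ be the hat-cobar construction and $\widehat\Lambda C_*(S)$ the hat-coHochschild complex of \cite[section 4]{RS}. They compute the homology of $\Omega|S|$ and of $\Lambda|S|$, naturally in $S$ \cite[Theorems 1--3]{RS}. The next statement shows that the converse of \cite[Corollary 1]{RS} fails.

\begin{corollary}
There is an inclusion $S\subset S'$ of finite simplicial sets with one vertex such that $\widehat\Lambda C_*(S)\to\widehat\Lambda C_*(S')$ is a quasi-isomorphism over every ground ring, while $\widehat\Omega C_*(S)\to\widehat\Omega C_*(S')$ is not a quasi-isomorphism over $\Z$ or over $\Q$.
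\end{corollary}

\begin{proof}
Replace $(X_k,Y)$ by a homotopy equivalent pair of finite simplicial complexes. Order the vertices and collapse a maximal tree which meets the subcomplex in a maximal tree. The first assertion follows from Theorem \ref{main} and the universal coefficient theorem. For the second, the relative Hurewicz theorem, applied to each component, shows that $H_{k-1}(\Omega X_k,\Omega Y)$ is a direct sum of copies of $\pi_k(X_k,Y)\cong K$.
\end{proof}

By Goodwillie's theorem \cite{Goodwillie}, the map of dg algebras $C_*(\Omega Y)\to C_*(\Omega X_k)$ likewise induces an isomorphism on Hochschild homology, although it is not a quasi-isomorphism.

\subsection{Algebraic $K$-theory of spaces}

For a connected space $B$ let $\mathbb S[\Omega B]$ be its spherical group ring, so that $A(B)=K(\mathbb S[\Omega B])$. We use two standard results. First, there is a natural equivalence
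\[
\mathrm{THH}(\mathbb S[\Omega B])\simeq\Sigma^\infty_+\Lambda B;
\]
see \cite[section IV.3]{NS}. Second, let a map of connective ring spectra be surjective on $\pi_0$ with nilpotent kernel. Then the cyclotomic trace identifies its relative $K$-theory with its relative integral topological cyclic homology \cite[Theorem 7.0.0.2]{DGM}.

\begin{corollary}\label{Atheory}
Let $(X',Y')$ be a connected finite cover of $(X_k,Y)$, and let $B$ be any connected CW complex. The map
\[
\mathbb S[\Omega(Y'\times B)]\to\mathbb S[\Omega(X'\times B)]
\]
induces equivalences on $\mathrm{THH}$, on $\mathrm{TC}$ and on algebraic $K$-theory. In particular,
\[
A(Y)\xrightarrow{\ \simeq\ }A(X_k)\qquad\text{for all } k\geq3.
\]
\end{corollary}

\begin{proof}
The functor $\Lambda$ preserves products. By Theorem \ref{main} and the K\"unneth theorem, the map on $\mathrm{THH}$ is therefore a homology isomorphism of connective spectra, hence an equivalence. It is a map of cyclotomic spectra, so it induces an equivalence on $\mathrm{TC}$. The map of ring spectra is an isomorphism on $\pi_0$, because $\pi_1(Y')\cong\pi_1(X')$. So its relative $K$-theory vanishes as well.
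\end{proof}

\subsection{Spaces of $h$-cobordisms}

Let $\mathcal H(W)$ be the stable space of smooth $h$-cobordisms on a compact smooth manifold $W$. Let $\mathrm{Wh}(W)$ be the cofiber of the natural map of spectra $\Sigma^\infty_+W\to A(W)$. The stable parametrized $h$-cobordism theorem \cite[Theorems 0.1 and 0.3]{WJR} gives an equivalence $\mathcal H(W)\simeq\Omega^{\infty+1}\mathrm{Wh}(W)$, natural for embeddings of codimension zero.

\begin{corollary}
For every $k\geq3$ there is a $(k-1)$-connected codimension zero embedding $W\subset W'$ of compact smooth manifolds with boundary such that $\mathcal H(W)\to\mathcal H(W')$ is a homotopy equivalence, although $W$ and $W'$ are not homotopy equivalent.
\end{corollary}

\begin{proof}
Embed a simplicial model of $(X_k,Y)$ in a Euclidean space, and let $W\subset W'$ be nested smooth regular neighborhoods. Taking $L$ to be a point in Theorem \ref{main}, we see that $\Sigma^\infty_+W\to\Sigma^\infty_+W'$ is an equivalence. By Corollary \ref{Atheory}, so is $A(W)\to A(W')$. Hence so is the map of cofibers.
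\end{proof}

\end{document}
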